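\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}
\def\R{\mathbf R}
\def\Z{\mathbf Z}
\def\E{\mathbf E}
\def\ve{\varepsilon}
\def\cL{\mathcal L}
\def\cS{\mathcal S}
\def\cK{\mathcal K}
\def\bj{\mathbf j}
\def\pf{\noindent{\bf Proof:} }
\def\qed{\hfill$\Box$\medskip}

\begin{document}
\title{\bf The Limit of Interacting Particle Systems to Hyperbolic Systems of Conservation Laws for BV Data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
It is an old open question whether a particle system with several conserved quantities follows the entropy solution of its Euler equations after shocks appear. Fritz and T\'oth studied it for a lattice gas whose stirring is accelerated by a factor $\sigma$, with $\sqrt N\ll\sigma\ll N$. They obtained subsequential limits for one $2\times2$ model and left uniqueness open. For data of small total variation, we prove convergence to the Glimm--Bianchini--Bressan solution for any number of species and arbitrary local exchange rates. This holds for $\sigma\ge N^{\alpha}$, $\alpha>1/2$, if the system is genuinely nonlinear, and for $\alpha>3/4$ if it is only strictly hyperbolic. The proof uses a random hyperbolic wave that carries the mass misplaced by the microscopic fluctuations. It needs no invariant measure, entropy or attractiveness.\\[2mm]
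{\it Mathematics Subject Classification:} 60K35, 82C22, 35L65.\\
{\it Key words and phrases:} Hydrodynamic limit, lattice gas, hyperbolic systems, shock waves
\end{abstract}
\tableofcontents

\section{Introduction}

A lattice gas with $n\ge2$ species has configurations $\eta=(\eta_j)_{j\in\Z}$ with $\eta_j\in\{e_0,\dots,e_n\}$. Here $e_1,\dots,e_n$ is the standard basis of $\R^n$, and $e_0=0$ is a hole. The generator is
\begin{equation}\label{gen}
\mathcal G\Phi(\eta)=\sum_{j}\big(\sigma+c_j(\eta)\big)\big(\Phi(\eta^{j,j+1})-\Phi(\eta)\big),
\end{equation}
where $\eta^{j,j+1}$ is $\eta$ with the sites $j$ and $j+1$ exchanged. The rate $c_0\ge0$ is a fixed function of finitely many sites, $c_j$ is its translate by $j$, and $\sigma$ is the rate of stirring. When space and time are both rescaled by a large factor $N$, the densities are expected to solve
\begin{equation}\label{euler}
u_t+f(u)_x=0,\qquad f(u)=\E_u[J_0],\quad J_j=c_j(\eta)(\eta_j-\eta_{j+1}).
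\end{equation}
Here $\E_u$ refers to independent sites with mean $u\in\Delta=\mathrm{conv}\{e_0,\dots,e_n\}$.

For systems, the justification of \eqref{euler} in the presence of shocks is a basic open problem on hydrodynamic limits. The relative entropy method stops when the solution ceases to be smooth, and coupling methods need a comparison principle, which systems lack. Fritz and T\'oth \cite{FT} took $\sqrt N\ll\sigma\ll N$. The stirring then acts as a vanishing viscosity $\ve=\sigma/N$, and the intermediate description is
\begin{equation}\label{visc}
u^\ve_t+f(u^\ve)_x=\ve u^\ve_{xx},\qquad u^\ve(0)=u_0.
\end{equation}
For a model with $n=2$ leading to the Leroux system, they showed by compensated compactness that all limit points are concentrated on entropy solutions. This does not identify the limit, or show that it is deterministic. The method also needs a large family of entropies, which a general system with $n\ge3$ does not have.

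Our aim is to identify the limit for general $n$ and general rates, in the class of data with small total variation. Our approach resembles an idea of Huang, Wang, Wang and Yang \cite{HWWY} for the Boltzmann equation. When an approximate wave pattern misplaces too much mass, they add to it a \emph{hyperbolic wave}. This wave solves the system linearized around the whole pattern, with the error as its source. What remains is estimated through its anti-derivative.

Let us explain why such a wave is needed here. During one viscous time unit, the particles misplace a mass of order $\sigma^{-1/2}$, in viscous units, and there are about $N/\sigma$ such periods. The sum of these errors is too large. But the conditional mean of each error is only of order $\sigma^{-1}$. A linear wave that transports the errors around the deterministic solution $u^\ve$ retains this cancellation, and its anti-derivative is of order $\sqrt N/\sigma$. This is small exactly in the range of \cite{FT}. The difficulty is that $u^\ve$ may contain arbitrarily many interacting waves. We handle this by an exact diagonalization, which gives a maximum norm estimate for the anti-derivative that is uniform in time.

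We now state the result. Given $u_0:\R\to\Delta$, let the $\eta_j(0)$ be independent with means $N\int_{j/N}^{(j+1)/N}u_0\,dx$, and put $u^N(t,x)=\eta_{\lfloor Nx\rfloor}(Nt)$. Fix $u_*\in\Delta$ at which $A=f'$ has real eigenvalues $\lambda_1<\dots<\lambda_n$, with unit right eigenvectors $r_i$. The $i$-th field is genuinely nonlinear at $u_*$ if $\nabla\lambda_i\cdot r_i\ne0$ there. In that case we orient $r_i$ so that this number is positive.

\begin{theorem}\label{main}
There is $\delta>0$, depending only on $f$ and $u_*$, with the following property. Assume that $|u_0(-\infty)-u_*|+\mathrm{TV}(u_0)\le\delta$ and $N^\alpha\le\sigma=o(N)$, where either
\begin{itemize}
\item[(i)] $\alpha>3/4$, or
\item[(ii)] $\alpha>1/2$ and all fields are genuinely nonlinear at $u_*$.
\end{itemize}
Then, for all $T,K,\beta,D>0$ and all large $N$, with probability at least $1-N^{-D}$,
\begin{equation}\label{rate}
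\sup_{0\le t\le T}\ \sup_{|x|,|y|\le K}\Big|\int_x^y(u^N-u^\ve)(t,z)\,dz\Big|\le N^{-\frac12+\beta}.
\end{equation}
Consequently, let $u^E$ be the vanishing viscosity solution of \eqref{euler} with datum $u_0$. If $N^{-1/2+2\beta}\le l_N\to0$, then
\begin{equation}\label{limit}
\sup_{0\le t\le T}\int_{-K}^K\Big|\frac1{l_N}\int_x^{x+l_N}u^N(t,z)\,dz-u^E(t,x)\Big|\,dx\to0
\end{equation}
in probability.
\end{theorem}

\begin{remark}
In case (ii), $u^E$ is the entropy solution given by the Glimm scheme \cite{BB}. The exponent $1/2$ in \eqref{rate} cannot be improved, by the central limit theorem at $t=0$. Since $\ve\gg N^{-1/2+\beta}$ for small $\beta$, the estimate also resolves the viscous shock layers.
\end{remark}

\begin{remark}
Let $c_0=c(a,b)$ when $(\eta_0,\eta_1)=(e_a,e_b)$, with $c(a,b)-c(b,a)=s_a-s_b$ for distinct numbers $s_0,\dots,s_n$. The model of \cite{FT} has this form. Denote the densities by $u^{(0)},\dots,u^{(n)}$. In the interior of $\Delta$ the eigenvalues are $z-\sum s_au^{(a)}$, where $z$ runs over the $n$ roots of $\sum u^{(a)}/(s_a-z)=0$. The derivative of each eigenvalue along its eigenvector $(u^{(a)}/(s_a-z))_a$ is $-2$. Thus case (ii) applies. It also applies to all small perturbations of these rates within a fixed range, whose invariant measures are in general unknown.
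\end{remark}

\begin{remark}
The theorem does not cover bounded $\sigma$ or large data. Without genuine nonlinearity it does not reach the exponent $1/2$.
\end{remark}

We next recall some earlier work. For smooth solutions, Euler limits follow from Yau's relative entropy method \cite{Yau,OVY,TV}. With shocks, attractive systems with one conservation law were treated by Rezakhanlou \cite{Re}. The approach of \cite{FT} was extended to anharmonic chains with two conservation laws by Fritz \cite{Fr} and Marchesani--Olla \cite{MO}. These works allow large data, but give limits only along subsequences. If $\ve\to0$ sufficiently slowly, one can combine the limit at fixed $\ve$ with \cite{BB} by a diagonal argument. A Gronwall estimate loses a factor $e^{C/\ve}$, however, so that this gives no power $\alpha<1$. To our knowledge, Theorem \ref{main} is the first convergence theorem with shocks for general systems in such a range.

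On the deterministic side, the limit $u^\ve\to u^E$ is due to Bianchini and Bressan \cite{BB}, and we use their wave decomposition. For related limits from the Navier--Stokes and Boltzmann equations, see \cite{CKV} and \cite{HWWY,CKK}. The use of anti-derivatives for shocks in systems goes back to \cite{Go,MN}. Our microscopic estimate is a version of the correlation function method of \cite{DPS}. Estimating frequency blocks along the flow is a familiar device for transport-diffusion equations, cf.\ \cite{Hm}.

The paper is organized as follows. Section 2 describes the viscous solution, diagonalizes the linearized system, and constructs the hyperbolic wave. Section 3 proves the theorem. The longer proofs, those of Propositions \ref{step}, \ref{lin} and \ref{nonlin}, are given in the Appendices.

\medskip\noindent{\bf Notations:} Constants $c,C$ do not depend on $N$. In the proofs of Lemmas \ref{diag} and \ref{max}, and in bounds written as $C\delta$, they do not depend on $\delta$ either. We write $X\prec Y$ if $X\le C_\beta N^\beta Y$ for every $\beta>0$. For random quantities, this is required outside an event of probability $O(N^{-D})$ for every $D$. We put $\langle x\rangle=(1+x^2)^{1/2}$. The letters $\rho,r$ denote powers of $2$ that are at least $1$.

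\section{Approximate Wave Patterns}

From now on we use viscous units, that is, we divide the macroscopic $t$ and $x$ by $\ve$. The lattice spacing becomes $h=1/\sigma$, the exchange rates become $h^{-2}+h^{-1}c_j$, and the final time is $T_*=T/\ve$. For a small $\kappa>0$, set
\begin{equation}\label{par}
\theta=N^{-\kappa},\quad \tau_m=m\theta,\quad M=\lceil T_*/\theta\rceil,\quad R_*=N^{2\kappa}T_*,\quad a=\sqrt{hR_*}=\frac{N^\kappa\sqrt{TN}}{\sigma}.
\end{equation}
We take $\kappa$ so small that, for large $N$, we have $a\le N^{-\kappa}$, and also $aT_*\le N^{-\kappa}$ in case (i). Note that $hM\le a^2$. We modify $f$ outside a neighborhood of $\Delta$ so that it is smooth with compact support.

\subsection{Viscous Wave}

Let $u(t,x)=u^\ve(\ve t,\ve x)$, so that $u_t+A(u)u_x=u_{xx}$. The following is contained in Theorem 1 and Sections 2 and 4--10 of \cite{BB}.

\begin{lemma}[\cite{BB}]\label{BB}
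If $\delta$ is small, then $u$ is global and $|u-u_*|+\|u_x(t)\|_{L^1}\le C\delta$. Moreover $u^\ve\to u^E$ in $C([0,T];L^1_{\rm loc})$. There is $\hat t=\hat t(\delta)\ge1$ such that, for $t\ge\hat t$, we have $|u_x|\le C\delta$ and
\[
u_x=\sum_iv_i\tilde r_i,\qquad v_{i,t}+(\tilde\lambda_iv_i)_x-v_{i,xx}=\phi_i.
\]
Here $|v_i|\le C|u_x|$, $\ |\tilde r_i-r_i(u)|+|\tilde\lambda_i-\lambda_i(u)|\le C|v_i|$, and
\[
\int_{\hat t}^\infty\!\!\int\Big(\sum_i|\phi_i|+\sum_{i\ne j}|v_iv_j|\Big)dx\,dt\le C\delta .
\]
\end{lemma}

By parabolic regularity, all derivatives of $u$ are bounded for $t\ge\hat t$. By Kato's inequality,
\begin{equation}\label{absv}
\varsigma_i:=|v_i|_t+(\tilde\lambda_i|v_i|)_x-|v_i|_{xx}\le|\phi_i|.
\end{equation}
Integration shows that $\varsigma_i$ is a measure of total variation at most $C\delta$. Let $\nu$ be the time marginal of $\sum_i|\varsigma_i|$. Fix a constant $\gamma_0>0$ that is small compared with $1$ and with the gaps between the $\lambda_i(u_*)$. Put
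\[
\omega_R(x)=\mathrm{sech}(\gamma_0x/R),\qquad \hat v_j=\omega_1*|v_j|,\qquad \hat v=\sum_j\hat v_j .
\]
All convolutions are in $x$. Finally, $t_0$ denotes the first $\tau_m$ with $\tau_m\ge\hat t$.

\subsection{Linearized System}

Anti-derivatives of perturbations of $u$ satisfy
\begin{equation}\label{Zeq}
Z_t+A(u)Z_x-Z_{xx}=F.
\end{equation}
Let $\cS(t,s)$ be the solution operator for $F=0$. Projecting \eqref{Zeq} on the eigenvectors of $A(u)$ leaves coupling terms that contain $Z_x$. The next lemma removes them.

\begin{lemma}\label{diag}
For $t\ge t_0$ there are row vectors $\ell_i(t,x)$ and speeds $\Lambda_i(t,x)$ with the following properties. The $\ell_i$ are within $C\delta$ of the basis dual to the $r_i(u_*)$, and
\begin{equation}\label{ell}
|\Lambda_i-\lambda_i(u)|+|\Lambda_{i,x}|+|\ell_{i,x}|\le C\hat v.
\end{equation}
If $Z$ solves \eqref{Zeq}, then $\xi_i=\ell_iZ$ solves
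\begin{equation}\label{xieq}
\cL_i\xi_i:=\xi_{i,t}+\Lambda_i\xi_{i,x}-\xi_{i,xx}=q_iZ+\ell_iF,
\end{equation}
where $|q_i|\le C\big(\sum_{j\ne i}\hat v_j+\omega_1*|u_x|^2\big)$.
\end{lemma}

\pf Put $\Lambda(\ell)=\lambda_i(u_*)+\ell\,r_i(u_*)-1$. For fixed $t$, consider the ordinary differential equation
\begin{equation}\label{ric}
2\ell_x=\mathcal N(\ell,u):=\ell\big(\Lambda(\ell)-A(u)\big).
\end{equation}
Normalize the left eigenvector $l_i(u)$ by $\Lambda(l_i(u))=\lambda_i(u)$. Then $\mathcal N(l_i(u),u)=0$. At $(l_i(u_*),u_*)$ the derivative $\mathcal N_\ell$ has the eigenvalues $1$ and $\lambda_i-\lambda_j$, $j\ne i$, which are real and nonzero. So if $\mathcal M(x)$ is uniformly close to this matrix, a Neumann series shows that $2g_x=\mathcal Mg+k$ has a unique bounded solution for bounded $k$, and
\begin{equation}\label{dich}
|g|\le Ce^{-2\gamma_0|\cdot|}*|k|.
\end{equation}
Since $|u_x|\le C\delta$, contraction gives a solution $\ell_i=l_i(u)+g$ of \eqref{ric} with $|g|\le C\delta$. Its derivatives are bounded because those of $u$ are. Applying \eqref{dich} with $k=-2l_i(u)_x$ gives $|g|\le C\hat v$. With $\Lambda_i=\Lambda(\ell_i)$, this and \eqref{ric} imply \eqref{ell}.

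We have
\[
\cL_i(\ell_iZ)=(\cL_i\ell_i)Z+\ell_iF+\big[\ell_i(\Lambda_i-A)-2\ell_{i,x}\big]Z_x,
\]
and the bracket vanishes. Set $q_i=\cL_i\ell_i$. Applying $\cL_i$ to \eqref{ric} yields
\[
2q_{i,x}=\mathcal N_\ell q_i+\mathcal N_u\cL_iu+O(|u_x|^2+\hat v^2).
\]
Here $\cL_iu=(\Lambda_i-A)u_x=O(\sum_{j\ne i}|v_j|+|u_x|^2+\hat v^2)$ and $\hat v^2\le C\omega_1*|u_x|^2$. The bound on $q_i$ now follows from \eqref{dich}. \qed

Let $G_iF$ be the solution of $\cL_i\zeta=F$, $\zeta(t_0)=0$, and define
\[
\|F\|_i=\sup_{[t_0,T_*]\times\R}G_i|F|.
\]
Thus $G_iF(t,x)$ is the expected integral of $F$ along the backward diffusion with speed $\Lambda_i$ that starts from $(t,x)$. By the maximum principle, for $F,F'\ge0$,
\begin{equation}\label{mp}
\pm\cL_i\zeta\ge F-F'\quad\Longrightarrow\quad\|F\|_i\le2\|\zeta\|_\infty+\|F'\|_i.
\end{equation}
If $F'$ is a measure in $t$ alone, $\|F'\|_i$ is replaced by its mass.

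\begin{lemma}\label{max}
For $j\ne i$ and any integrable kernel $\Gamma\ge0$,
\begin{equation}\label{kato}
\|\Gamma*|v_j|\|_i\le C\delta\|\Gamma\|_{L^1},\qquad \|\omega_1*|u_x|^2\|_i\le C\delta .
\end{equation}
Every bounded solution of \eqref{Zeq} on $[s,T_*]$, $s\ge t_0$, extended by zero to $t<s$, satisfies
\begin{equation}\label{sup}
\|Z\|_\infty+\max_i\|\xi_{i,x}^2\|_i^{1/2}\le C\big(\|Z(s)\|_\infty+\max_i\|F\|_i\big).
\end{equation}
\end{lemma}

\pf Let $\zeta=\int_{-\infty}^x\Gamma*|v_j|$. By \eqref{absv},
\[
\cL_i\zeta=\Lambda_i\,\Gamma*|v_j|-\Gamma*(\tilde\lambda_j|v_j|)+O(\|\Gamma\|_{L^1})\nu .
\]
The ranges of $\Lambda_i$ and $\tilde\lambda_j$ are separated, so \eqref{mp} gives the first bound in \eqref{kato}.

Next let $\zeta=\omega_1*|u-u_*|^2$ and $u^z=u(t,x+z)$. Then
\[
\cL_i\zeta=-2\omega_1*|u_x|^2+2\int\omega_1(z)(u^z-u_*)\cdot(\Lambda_i-A(u^z))u^z_x\,dz .
\]
We have $|\Lambda_i-\lambda_i(u^z)|\le C(\hat v+|u^z-u|)$. Hardy's inequality with exponential weight gives $\int\omega_1(z)|u^z-u|^2dz\le C\omega_1*|u_x|^2$. The last term above is therefore at most $C\delta(\sum_{j\neq i}\hat v_j+\omega_1*|u_x|^2)$, and \eqref{mp} gives the second bound.

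Hence $\|q_i\|_i\le C\delta$, and the bound on $\|Z\|_\infty$ follows from \eqref{xieq} by absorption. The other part of \eqref{sup} follows from \eqref{mp} and the identity $\cL_i\xi_i^2=-2\xi_{i,x}^2+2\xi_i(q_iZ+\ell_iF)$. \qed

On bounded time intervals, \eqref{Zeq} is controlled by Duhamel's formula for the heat equation. Together with \eqref{sup}, this gives, for $0\le s<t\le T_*$,
\begin{equation}\label{S}
\begin{gathered}
\|\cS(t,s)g\|_\infty\le C\|g\|_\infty,\qquad
\|\partial_x\cS(t,s)g\|_\infty\le C\big(1+(t-s)^{-1/2}\big)\|g\|_\infty,\\
\|\partial_x\cS(t,s)g\|_\infty\le C\|g_x\|_\infty\quad\text{if }t-s\le1 .
\end{gathered}
\end{equation}

\subsection{Extra Mass}

The height function $H(t,x)\in\R^n$ is continuous in $x$, with $H_x=\eta_j(t)$ on $(jh,(j+1)h)$ and $H(0,0)=0$. An exchange of the sites $j,j+1$ changes its value at the node $(j+1)h$ by $-h(\eta_j-\eta_{j+1})$, and leaves the other nodes fixed.

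Let $S_t$ be the solution operator of $U_t+f(U_x)=U_{xx}$ on Lipschitz functions. Since $f$ is bounded and Lipschitz, Duhamel's formula gives, for $t\le1$,
\begin{equation}\label{St}
\|\partial_xS_tU\|_\infty\le\|U_x\|_\infty+C,\qquad \|S_tU-S_tU'\|\le C\|U-U'\|.
\end{equation}
The second bound holds both in the maximum norm and in the norm $\|g\|_{\rm w}=\sup e^{-|x|}|g|$.

\begin{proposition}\label{step}
Uniformly over deterministic initial configurations, $0\le t\le\theta$ and $x\in\R$, the difference $E=H(t)-S_tH(0)$ satisfies
\[
|\E E(x)|\prec h,\qquad \E|E(x)|^2\prec h,\qquad |E(x)|\prec\sqrt h .
\]
\end{proposition}

The proof is in Section \ref{A1}. We define the extra mass of the $m$-th period by
\[
E_m=H(\tau_m)-S_\theta H(\tau_{m-1}),\qquad 1\le m\le M.
\]
By \eqref{St}, $|\partial_xE_m|\le C$. By the Markov property, Proposition \ref{step} applies to $E_m$ conditionally on the past up to time $\tau_{m-1}$.

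\subsection{Hyperbolic Wave}

Let $\chi$ be a cutoff with $|\chi'|\le1$, equal to $1$ for $|x|\le R_*$ and to $0$ for $|x|\ge R_*+1$. The hyperbolic wave that starts at time $s\in\{0,t_0\}$ from the datum $g$ has the anti-derivative
\begin{equation}\label{b}
b(t)=\cS(t,s)g+\sum_{s<\tau_m\le t}\cS(t,\tau_m)(\chi E_m).
\end{equation}
The approximate wave pattern is $u+b_x$. All estimates on $b$ come from the following lemma.

\begin{lemma}\label{sum}
Let $L_m$ be deterministic bounded linear maps from the bounded continuous functions to a Hilbert space. Then
\[
\Big|\sum_{m\le M}L_m(\chi E_m)\Big|\prec\sqrt h\Big(\sum_m\|L_m\|^2\Big)^{1/2}.
\]
\end{lemma}

\pf By a union bound over the nodes, $\max_m\|\chi E_m\|_\infty\prec\sqrt h$. We may therefore replace $\chi E_m$ by zero whenever its norm exceeds $N^\beta\sqrt h$. By the second moment bound, this changes its conditional mean by $O(N^{-D})$. The conditional means contribute $\prec h\sum\|L_m\|$, which is acceptable because $hM\le1$. To the rest we apply Azuma's inequality in Hilbert space \cite{Pi}: martingale differences with $|d_m|\le c_m$ satisfy $\mathbf P(|\sum d_m|\ge\lambda)\le2\exp(-\lambda^2/(2\sum c_m^2))$. \qed

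\section{Proof of Main Result}

\subsection{Reformulation of the Problem}

Let $U(0,x)=\int_0^xu(0,y)\,dy$ and $U(t)=S_tU(0)$, so that $U_x=u$. Define $\tilde H$ by $\tilde H(0)=U(0)+\chi(H(0)-U(0))$. It evolves by $S_t$ between the times $\tau_m$, and it jumps by $\chi E_m$ at $\tau_m$. Then $Z=\tilde H-U$ satisfies, for $s\in\{0,t_0\}$ and $t\ge s$,
\begin{equation}\label{duh}
Z=b+\mathcal TZ,\qquad \mathcal TZ(t)=-\int_s^t\cS(t,t')Q(u,Z_x)(t')\,dt'.
\end{equation}
Here $b$ is given by \eqref{b} with $g=Z(s)$, and $Q(u,w)=f(u+w)-f(u)-A(u)w$. The function $Q$ is globally Lipschitz in $w$, and $|Q|\le C|w|^2$. By \eqref{S}, the Picard iterates of the Volterra equation \eqref{duh}, started from $b$, converge to $Z$ uniformly, together with their $x$-derivatives. So it is enough to bound the iterates.

\begin{theorem}\label{scaled}
Under the assumptions of Theorem \ref{main}, $\sup_{[0,T_*]\times\R}|Z|\prec a$.
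\end{theorem}

This implies Theorem \ref{main}, as follows. The expectations of $\|(1-\chi)E_m\|_{\rm w}$ and $\|H(0)-\tilde H(0)\|_{\rm w}$ are at most $CR_*e^{-R_*}$. By Markov's inequality and \eqref{St}, outside an event of probability $O(N^{-D})$,
\[
\max_m\|H(\tau_m)-\tilde H(\tau_m)\|_{\rm w}\le C^{M+1}e^{-R_*/2}\le e^{-R_*/4}.
\]
This difference is negligible for $|x|\le K/\ve$. For intermediate times, apply Proposition \ref{step} on a time grid of mesh $N^{-10}$. Outside a negligible event, no bond in this region has more than $\log^2N$ exchanges between two grid times. Hence $|H-U|\prec a$ on $[0,T_*]\times[-K/\ve,K/\ve]$.

In macroscopic units this bound is $\ve a=\sqrt T\,N^{\kappa-1/2}$. Since $\kappa$ is arbitrarily small, \eqref{rate} follows. Finally, \eqref{limit} follows from \eqref{rate} and Lemma \ref{BB}.

\subsection{Pointwise Estimates}

The gradient is largest just after a jump. We record this in the weight
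\[
\mu(t)=\frac1{t-s+h}+\frac1{M(t-\tau_m+h)},\qquad s\le\tau_m\le t<\tau_{m+1}.
\]
It satisfies $c/T_*\le\mu\le2/h$. Direct integration gives, for all $R>0$,
\begin{equation}\label{mu}
\int\mu\prec1,\qquad \frac1R\int_{t-R}^t\mu\prec\mu(t),\qquad\int_s^t\frac{\mu(t')\,dt'}{\sqrt{t-t'}}\prec\sqrt{\mu(t)}.
\end{equation}
Here and below, time integrals are restricted to $[s,T_*]$.

This weight suffices in case (i). In case (ii) we also have to show that $Z_x$ is much smaller than $Z$ away from the waves of $u$. For the following definitions and the two propositions, $s=t_0$. The local wave strength is measured by
\[
V_R(t,x)=\sum_j\omega_R*|v_j|(t,x)+\nu([t-R,t]),\qquad \Theta_\rho=\sum_{r\ge\rho}\frac{V_{r^2}}r\le\frac C\rho .
\]

An \emph{$i$-curve} is a Lipschitz curve $x=\gamma(t)$ whose speed differs from $\lambda_i(u_*)$ by at most a quarter of the smallest gap between the eigenvalues. A function $p\ge0$ is \emph{of type $(k,\rho)$} if, for all $i$-curves with $i\ne k$, all $t$ and all $r\ge\rho$,
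\begin{equation}\label{type}
\int_{t_0}^{T_*}p(t',\gamma(t'))\,dt'\le1,\qquad \int_{t-r^2}^tp(t',\gamma(t'))\,dt'\le r\,\Theta_r(t,\gamma(t)).
\end{equation}
A family $(p_{k,\rho})$ is \emph{admissible} if $p_{k,\rho}$ is of type $(k,\rho)$, $p_{k,\rho}\le\min(\Theta_\rho,\rho^{-2})$, and $p_{k,1}=0$.

Let $I=\sum_{1\le\rho\le\rho_N}P_\rho$ be a smooth Littlewood--Paley decomposition in $x$, with $N\le\rho_N<2N$. The block $P_\rho$ contains the frequencies of size $1/\rho$. In addition, $P_1$ contains all higher frequencies and $P_{\rho_N}$ all lower ones. We say that $Z\in\cK(\lambda)$ if there is an admissible family such that the $\xi_k=\ell_kZ$ satisfy
\begin{equation}\label{K}
|\xi_k|\le\lambda,\qquad\|\xi_{k,x}^2\|_k\le\lambda^2,\qquad
|\partial_xP_\rho\xi_k|\le\lambda\big(\sqrt\mu+\Theta_\rho+\rho\,p_{k,\rho}\big).
\end{equation}
Admissible families form a convex set, so $\cK(\lambda)+\cK(\lambda')\subset\cK(\lambda+\lambda')$.

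\begin{proposition}\label{lin}
There is a deterministic admissible family $(p^0_{k,\rho})$ such that, for all $\tau\ge t_0$ and all bounded continuous $g$,
\[
\big|\partial_xP_\rho\big(\ell_k\cS(t,\tau)g\big)\big|\prec\|g\|_\infty\big((t-\tau)^{-1/2}+\Theta_\rho+\rho\,p^0_{k,\rho}\big).
\]
\end{proposition}

\begin{proposition}\label{nonlin}
Suppose that all fields are genuinely nonlinear. If $Z\in\cK(\lambda)$, then $\mathcal TZ\in\cK(\lambda')$ with $\lambda'\prec\lambda^2$.
\end{proposition}

Both are proved in Section \ref{A3}. We can now estimate the hyperbolic wave.

\begin{lemma}\label{bl}
Suppose that $\|g\|_\infty+\sqrt h\|g_x\|_\infty\prec a$. Then $|b|\prec a$ and $|b_x|\prec a\sqrt{1+\mu}$, simultaneously on $[s,T_*]\times\R$. If $s=t_0$, then $b\in\cK(\lambda)$ with $\lambda\prec a$.
\end{lemma}

\pf Consider the last inequality in \eqref{K}, for $\tau_m\le t<\tau_{m+1}$. By the last bound in \eqref{S}, Proposition \ref{lin} remains true with $(t-\tau+h)^{-1/2}$ in place of $(t-\tau)^{-1/2}$, provided that $\sqrt h\|g_x\|_\infty$ is added to $\|g\|_\infty$. This takes care of the terms of \eqref{b} that contain $g$ and $E_m$. At a fixed point, Lemma \ref{sum} bounds the sum of the earlier terms, in the sense of $\prec$, by
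\[
\Big(h\sum_{m'<m}\frac1{t-\tau_{m'}}+hM(\Theta_\rho+\rho p^0_{k,\rho})^2\Big)^{1/2}\prec a\big(\sqrt\mu+\Theta_\rho+\rho p^0_{k,\rho}\big).
\]
Here we used $h/\theta\le Ca^2/T_*$.

To make this uniform, note that the earlier terms have been smoothed for a time at least $\theta$. Their sum is therefore Lipschitz on $[\tau_m,\tau_{m+1})\times\R$ with constant $N^C$. It is negligible for $|x|\ge N^C$, and the majorant is at least $N^{-C}$. Divide the remaining region into polynomially many sufficiently small cells. In each cell choose a point where the deterministic majorant is at most twice its infimum, and take a union bound.

The bounds on $b$ and $b_x$ follow in the same way from \eqref{S}. For the second inequality in \eqref{K}, fix $(t,x)$ and apply Lemma \ref{sum} with the Hilbert norm $(G_k|w|^2(t,x))^{1/2}$. By \eqref{sup}, all the $\|L_m\|$ are bounded. Since $\xi_{k,x}^2\le N^C$, the function $G_k\xi_{k,x}^2$ is H\"older continuous with constant $N^C$. So the same union bound applies. \qed

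\noindent{\bf Proof of Theorem \ref{scaled}:} Let $\lambda=N^\beta a$, where $0<\beta<\kappa/2$ is arbitrary. We work outside an event of probability $O(N^{-D})$.

First take $s=0$. By Hoeffding's inequality, $Z(0)$ satisfies the hypothesis of Lemma \ref{bl}. Let $T'=T_*$ in case (i), and $T'=t_0$ in case (ii). In both cases $aT'\le CN^{-\kappa}$. If $|Y_x|\le\lambda\sqrt{1+\mu}$ on $[0,T']$, then \eqref{S} and \eqref{mu} give
\[
|\mathcal TY|\prec\lambda^2T',\qquad|\partial_x\mathcal TY|\prec\lambda^2(T'+\sqrt\mu).
\]
Hence all Picard iterates, and $Z$ itself, satisfy $|Z|\le\lambda$ and $|Z_x|\le\lambda\sqrt{1+\mu}$ on $[0,T']$. This proves case (i).

In case (ii), it shows that $Z(t_0)$ satisfies the hypothesis of Lemma \ref{bl}. Now take $s=t_0$, so that $b\in\cK(\lambda/2)$. Since $\lambda\le N^{-\kappa/2}$, Proposition \ref{nonlin} shows that $\mathcal T$ maps $\cK(\lambda)$ into $\cK(\lambda/2)$. So all iterates lie in $\cK(\lambda)$, and $|Z|\le C\lambda$. \qed

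\section{Appendices}

\subsection{Proof of Proposition \ref{step}}\label{A1}

In this subsection $\mathcal G$ has the rescaled rates. Let $\pi_t$ be the law of $\eta(t)$. Let $\varpi_t$ be the product measure whose means $\bar\eta_j$ solve the mean field equation
\[
\partial_t\bar\eta_j=\varpi_t(\mathcal G\eta_j)=\Delta_h\bar\eta_j-\nabla_h\varpi_t(J_j),\qquad\bar\eta(0)=\eta(0).
\]
Here $\Delta_h$ is the lattice Laplacian and $\nabla_h$ is the backward difference quotient. This is a master equation with nonnegative rates, so $\bar\eta_j\in\Delta$. The operator $\nabla_h^le^{t\Delta_h}$ has norm at most $C(t+h^2)^{-l/2}$ on bounded sequences. Thus, for $t\le1$,
\begin{equation}\label{grad}
\Gamma(t):=\sup_j|\nabla_h\bar\eta_j(t)|\prec(t+h^2)^{-1/2}.
\end{equation}
Let $D_k(t)$ be the supremum of $|(\pi_t-\varpi_t)\Phi|$ over all functions $|\Phi|\le1$ of at most $k$ sites.

\medskip\noindent\underline{Step 1. The stirring kernel.}
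For a tuple $\bj$ of $k$ distinct sites and a bond $e$, let $\bj^e$ be the image of $\bj$ under the transposition of the endpoints of $e$. Let $\mathsf p_t(\mathbf i,\bj)$ be the symmetric kernel of the walk that performs each transposition at rate $h^{-2}$. With $L=1+\sqrt t/h$, we claim that
\begin{equation}\label{ker}
\mathsf p_t(\mathbf i,\bj)\le C_kL^{-k},\qquad|\mathsf p_t(\mathbf i,\bj^e)-\mathsf p_t(\mathbf i,\bj)|\le C_kL^{-k-1}.
\end{equation}
For symmetric exclusion from a deterministic configuration, the probability that $k$ given sites are all occupied is at most the product of the individual probabilities \cite[Ch.~VIII, Prop.~1.7]{Li}. This gives the first bound.

For the second, build the stirring from clocks of rate $2h^{-2}$ and fair coins. Follow the two trajectories that start at the endpoints of $e$, until a clock rings on a bond joining them. Reversing that coin preserves the law and exchanges the later histories of $\bj$ and $\bj^e$. Before that time, the distance between the two trajectories is a simple random walk on $\{1,2,\dots\}$, killed at rate $2h^{-2}$ at $1$. It survives up to time $t/2$ with probability at most $C/L$. So $\|\mathsf p_{t/2}(\bj^e,\cdot)-\mathsf p_{t/2}(\bj,\cdot)\|_{\ell^1}\le C/L$. The Chapman--Kolmogorov equation now gives the second bound in \eqref{ker}.

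The mass of $\mathsf p_t(\mathbf i,\cdot)$ outside $|\bj-\mathbf i|\le L\log^2N$ is $O(N^{-D})$. Let $\mathcal C$ be the set of tuples with two entries at distance at most $k_0$, where $k_0$ is a constant that is large compared with the range of $c_0$. Counting tuples in \eqref{ker}, we obtain
\begin{equation}\label{ker2}
\begin{gathered}
\sum_{\bj\in\mathcal C}\mathsf p_t(\mathbf i,\bj)\prec\frac h{\sqrt t},\qquad
\frac1h\sum_{\bj,e}|\mathsf p_t(\mathbf i,\bj^e)-\mathsf p_t(\mathbf i,\bj)|\prec\frac1{\sqrt t},\\
\frac1h\sum_{\bj\in\mathcal C,\,e}|\mathsf p_t(\mathbf i,\bj^e)-\mathsf p_t(\mathbf i,\bj)|\prec\frac h{t+h^2}.
\end{gathered}
\end{equation}

\noindent\underline{Step 2. Correlations.}
Fix $k$ species. Let $\Phi^l_j$ be the indicator that the $l$-th of them occupies the site $j$. Put $\Phi_\bj=\prod_l\Phi^l_{j_l}$ and $d(t,\bj)=(\pi_t-\varpi_t)\Phi_\bj$. Then
\[
\mathcal G\Phi_\bj=\sum_e(h^{-2}+h^{-1}c_e)(\Phi_{\bj^e}-\Phi_\bj),
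\]
where only bonds touching $\bj$ contribute. For such bonds set
\[
g_e(\bj)=\pi_t(c_e\Phi_\bj)-\sum_{l:\,j_l\in e}\varpi_t(c_e\Phi^l_{j_l})\prod_{l'\ne l}\varpi_t(\Phi^{l'}_{j_{l'}}).
\]
For $\bj\notin\mathcal C$ this equals $(\pi_t-\varpi_t)(c_e\Phi_\bj)$. Hence $|g_e|\le C(D_{k+k_0}+1_{\mathcal C})$. By the product rule,
\[
\partial_td=h^{-2}\sum_e\big(d(\bj^e)-d(\bj)\big)+h^{-1}\sum_e\big(g_e(\bj^e)-g_e(\bj)\big)+O(\Gamma+\Gamma^2)1_{\mathcal C}.
\]
Indeed, only bonds containing two entries of $\bj$ give a remainder. For the stirring it is $h^{-2}$ times a product of two increments of $\bar\eta$. For the other part it is $O(h^{-1})$ times one increment.

Apply Duhamel's formula, and move the transposition in the second sum onto the kernel. By \eqref{ker2},
\[
D_k(t)\prec h+\int_0^t\frac{D_{k+k_0}(t')+h(1+\Gamma(t')^2)}{\sqrt{t-t'}}\,dt'.
\]
With \eqref{grad}, this gives $\int_0^\theta D_k\prec h+\sqrt\theta\int_0^\theta D_{k+k_0}$. Since $D_k\le2$, iterating $\lceil2/\kappa\rceil$ times yields, for every fixed $k$,
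\begin{equation}\label{Dk}
\int_0^\theta D_k\,dt\prec h .
\end{equation}

\noindent\underline{Step 3. Mean and variance.}
At the nodes, $H$ has the drift $\Delta_hH-J$. Therefore
\[
H(t)=\bar H(t)-\int_0^tY(t')\,dt'+W,\qquad Y(t')=e^{(t-t')\Delta_h}\big(J(\eta(t'))-\varpi_{t'}J\big),
\]
where $\bar H(t)=e^{t\Delta_h}H(0)-\int_0^te^{(t-t')\Delta_h}\varpi_{t'}J\,dt'$ and $W$ is a stochastic integral with mean zero. Each node makes jumps of size $O(h)$ at rate $O(h^{-2})$. So $\E|W|^2\le C\int_0^th(t-t')^{-1/2}dt'\le Ch$. Also $|\E Y|\le CD_{k_0}$. Since distant currents are independent under $\varpi_{t'}$,
\[
\E|Y(t')|^2\le CD_{2k_0}(t')+Ch(t-t')^{-1/2}.
\]
By \eqref{Dk}, the mean and the second moment of $H(t)-\bar H(t)$ are both $\prec h$.

We next compare $\bar H$ with $S_tH(0)$. For $|g|\le1$ constant on cells, the local limit theorem for simple random walk \cite[Ch.~2]{LL} gives
\[
\|(e^{t\Delta_h}-e^{t\partial_x^2})g\|_\infty+\sqrt t\,\|(\nabla_he^{t\Delta_h}-\partial_xe^{t\partial_x^2})g\|_\infty\prec\frac h{\sqrt t+h}.
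\]
Since $H(0)$ is Lipschitz, it also gives $\|(e^{t\Delta_h}-e^{t\partial_x^2})H(0)\|_\infty\prec h$. Moreover $\varpi_tJ_j=f(\bar\eta_j)+O(h\Gamma)$. Subtracting the Duhamel formulas for the slopes, we find that $X=\int_0^\theta\|\bar\eta(t)-\partial_xS_tH(0)\|_\infty dt$ satisfies $X\prec h+\sqrt\theta X$. Hence $X\prec h$. Subtracting the formulas for the heights then gives $|\bar H(t)-S_tH(0)|\prec h$. This proves the first two assertions at the nodes, and elsewhere by Lipschitz continuity.

\medskip\noindent\underline{Step 4. Concentration.}
Fix $(t,x)$, and let $\mathsf M_\tau$ be the conditional expectation of $H(t,x)$ given the past up to time $\tau$. Step 3 holds for every initial configuration. So, by the strong Markov property, for every stopping time $\tau\le t$,
\[
|\mathsf M_\tau-S_{t-\tau}H(\tau)(x)|\prec h,\qquad\E\big[|\mathsf M_t-\mathsf M_\tau|\,\big|\,\mathcal F_\tau\big]\prec\sqrt h ,
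\]
with deterministic bounds. At any instant at most one exchange occurs, and it changes $H$ by $O(h)$. By the first bound and \eqref{St}, the jumps of $\mathsf M$ are $\prec h$. Thus $\E[|\mathsf M_t-\mathsf M_{\tau-}|\,|\,\mathcal F_\tau]\le B$ for all $\tau$, with a constant $B\prec\sqrt h$. Under this condition, the John--Nirenberg inequality for martingales \cite{DM} states that $\mathbf P(|\mathsf M_t-\mathsf M_0|>\lambda)\le Ce^{-c\lambda/B}$. This proves the third assertion. \qed

\subsection{Properties of the Weights}

Put $\varphi_\rho(x)=\rho^{-1}\langle x/\rho\rangle^{-4}$.

\begin{lemma}\label{W1}
\begin{itemize}
\item[(1)] For $t'\le t$, $\ \Theta_\rho(t',y)\le C\big(1+(t-t'+|y-x|)/\rho^2\big)^{1/2}\Theta_\rho(t,x)$.
\item[(2)] If $p$ is of type $(k,r)$, then so is $C^{-1}\varphi_r*p$. Moreover $\min(1,\rho/r)\,p$ is of type $(k,\rho)$.
\item[(3)] $C^{-1}\hat v_j$ is of type $(j,1)$, and $r^{-2}V_{r^2}\le C\sum_jp_j$ with $p_j$ of type $(j,r)$.
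\end{itemize}
\end{lemma}

\pf By \eqref{absv}, $|\partial_t\,\omega_R*|v_j||\le CR^{-1}\omega_R*|v_j|+\nu$ for $R\ge1$. Hence $V_R(t',y)\le CV_{2R}(t,x)$ when $0\le t-t'\le R$ and $|y-x|\le R$. Since $V_R$ increases with $R$, (1) follows. Assertion (2) follows from (1), the translation invariance of the class of $i$-curves, and the monotonicity of $\Theta_r$ in $r$.

For (3), let $\gamma$ be an $i$-curve with $i\ne j$, and let $\Omega$ be a primitive of $\omega_1$. Test \eqref{absv} with $\Omega(y-\gamma(t'))$. The main term is $[(\tilde\lambda_j-\dot\gamma)\omega_1+\omega_1']\,|v_j|$. It has a fixed sign and modulus at least $c\,\omega_1|v_j|$, because $\gamma_0$ is small. So
\begin{equation}\label{flux}
\int\hat v_j(t',\gamma(t'))\,dt'\le C\delta .
\end{equation}
Now multiply the test function by $\omega_R(y-\gamma(t))$ and integrate over $[t-R,t]$. The terms with derivatives of $\omega_R$, the boundary terms and the source contribute at most $CV_{2R}(t,\gamma(t))$. Since $\omega_1\le C\omega_1\omega_R+CR^{-1}\omega_R$, we get $\int_{t-R}^t\hat v_j(t',\gamma(t'))\,dt'\le CV_{2R}(t,\gamma(t))$. This is the claim for $\hat v_j$.

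Finally, $r^{-2}\omega_{r^2}*|v_j|\le Cr^{-2}\omega_{r^2}*\hat v_j$, and the right side is a constant multiple of a function of type $(j,r)$, by (1). The function $r^{-2}\nu([t-r^2,t])$ satisfies \eqref{type} up to a constant by Fubini's theorem. \qed

Let $X(t')$ be the solution of $\dot X=\Lambda_k(t',X)$ with $X(t)=x$. It is a $k$-curve. For a fixed $c_1>0$, define
\[
I_{k,\rho}p(t,x)=\int_{t_0}^te^{-c_1(t-t')/\rho^2}(\varphi_\rho*p)(t',X(t'))\,dt'.
\]

\begin{lemma}\label{W2}
Let $p$ be of type $(j,\rho)$, with $\rho\le\rho_N$. If $j\ne k$, then $I_{k,\rho}p\le C\rho\Theta_\rho$. If $j=k$, then $\rho^{-2}\min(1,I_{k,\rho}p)\prec p'$ for some $p'$ of type $(k,\rho)$ with $p'\le\min(\Theta_\rho,\rho^{-2})$.
\end{lemma}

\pf For $j\ne k$, split the integral into intervals of length $\rho^2$, and use \eqref{type} and Lemma \ref{W1}(1). This argument also works with $\varphi_{\rho^2}$ in place of $\varphi_\rho$.

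Let $j=k$ and $I=I_{k,\rho}p$. We have $\varphi_\rho\le\rho\varphi_{\rho^2}$. In $\varphi_{\rho^2}*p$, the curve $X$ may be replaced by a line through $(t,x)$ of another family, at the cost of a factor $C\langle(t-t')/\rho^2\rangle^4$. So $I\le C\rho^2\Theta_\rho\le CN$. This gives the pointwise bounds.

It remains to verify \eqref{type}. We have $(\partial_t+\Lambda_k\partial_x+c_1\rho^{-2})I=\varphi_\rho*p$. With $C$ as in \eqref{ell}, put
\[
g=\log(1+I)\,\exp\Big(-C\sum_{i\ne k}\int_{t_0}^t\hat v_i(t',X(t'))\,dt'\Big).
\]
By \eqref{flux}, $\min(1,I)\le Cg$. Using \eqref{ell} and $I/(1+I)\ge cg/\log N$, we find
\begin{equation}\label{geq}
g_t+(\Lambda_kg)_x+\frac{c\,g}{\rho^2\log N}\le\tilde p:=\varphi_\rho*p+C\hat v_k\log N .
\end{equation}
By Lemma \ref{W1}, $\tilde p/(C\log N)$ is of type $(k,\rho)$.

Let $\gamma$ be an $i$-curve, say with $i<k$. Let $R=r^2\log^2N$ with $r\ge\rho$, or $R=\infty$. Define
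\[
\mathcal F(y)=\int_{t_0}^te^{-(t-t')/R}\big[(\Lambda_k-\dot\gamma)g\big](t',\gamma(t')+y)\,dt'.
\]
Here $c\le\Lambda_k-\dot\gamma\le C$. Integrate \eqref{geq} along $\gamma+y$ with this weight. The boundary term vanishes at $t_0$ and has a good sign at $t$. So
\[
\mathcal F'(y)+\frac{c\,\mathcal F(y)}{\rho^2\log N}\le\int_{t_0}^te^{-(t-t')/R}\,\tilde p(t',\gamma(t')+y)\,dt'.
\]
The right side is $\prec1$ if $R=\infty$, and $\prec\langle y/r^2\rangle^{1/2}r\Theta_r(t,\gamma(t))$ otherwise. Integrating from $y=-\infty$ gives $\rho^{-2}\mathcal F(0)\prec1$ and $\rho^{-2}\mathcal F(0)\prec r\Theta_r$, respectively. For $i>k$ one integrates from $+\infty$. \qed

\begin{lemma}\label{W3}
For an admissible family and $i\ne k$, we have $\|\varphi_\rho*p_{k,\rho}\|_i\prec1$. If the $i$-th field is genuinely nonlinear, then $\|\Theta_1^2\|_i\prec1$.
\end{lemma}

\pf Interpolate the diffusion path defining $G_i$ linearly, on a time grid of mesh $\log^2N$. Outside an event of probability $O(N^{-10})$, the result is an $i$-curve within distance $C\log^2N$ of the path, except on one incomplete grid interval. The function $\varphi_\rho*p_{k,\rho}$ is bounded, and a translation by $z$ changes it by a factor at most $C\langle z\rangle^4$. So the first claim follows from \eqref{type}.

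For the second claim, we first show that
\begin{equation}\label{pos}
\int_{t_0}^{T_*}\!\!\int(v_i^+)^2\,dx\,dt\prec1 .
\end{equation}
Let $\Psi(v)=\int_0^{v^+}\log(1+Ny)\,dy$ and $\tilde v=v_i\Psi'(v_i)-\Psi(v_i)$. Then $\frac12(v_i-1/N)^+\le\tilde v\le v_i^+$. Multiply the equation for $v_i$ by $\Psi'(v_i)$, and use the dissipation to absorb the term containing $\tilde\lambda_i-\lambda_i(u)=O(v_i)$. This gives
\[
\frac d{dt}\int\Psi(v_i)+\int\lambda_i(u)_x\,\tilde v\le C\int(v_i^+)^3+C\log N\int|\phi_i| .
\]
Where $v_i>0$, we have $\lambda_i(u)_x\ge cv_i-C\sum_{j\ne i}|v_j|$. Now \eqref{pos} follows from Lemma \ref{BB} and $T_*\le N$.

For $z\ne0$, let $m_z$, $m_z^+$ and $m_z^\perp$ be the integrals of $\sum_j|v_j|$, $v_i^+$ and $\sum_{j\ne i}|v_j|$ over the interval between $x$ and $x+z$. Put $w=u(t,x+z)-u(t,x)$. The function $Y=z^{-1}\int_x^{x+z}u\,dy-u$ is $O(\delta)$ and solves \eqref{Zeq} with $F=-Q(u,w)/z$. Moreover
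\[
w=\vartheta\, r_i(u_*)+O(m_z^\perp+\delta m_z),\qquad|\vartheta|\ge m_z-m_z^\perp-2m_z^+,
\]
where $\vartheta=\int_x^{x+z}v_i\,dy$. By genuine nonlinearity,
\[
\ell_iQ(u,w)\ge c\,m_z^2-C(m_z^+)^2-C(m_z^\perp)^2.
\]
We have $(m_z^+)^2/|z|\le\int(v_i^+)^2dx$, and $\|m_z^\perp/|z|\|_i\le C$ by \eqref{kato}. Thus \eqref{xieq}, \eqref{mp} and \eqref{pos} give $\|m_z^2/|z|\|_i\prec1$, uniformly in $z$.

Since $\sum_j\omega_R*|v_j|=\int|\omega_R'(z)|m_z\,dz$, the Cauchy--Schwarz inequality gives $\|V_R^2/R\|_i\prec1$. The part containing $\nu$ is bounded by Fubini's theorem. Finally, $\Theta_1^2\prec\sum_{r\le\rho_N}V_{r^2}^2/r^2+N^{-2}$. \qed

\subsection{Proof of Propositions \ref{lin} and \ref{nonlin}}\label{A3}

\noindent\underline{Step 1. A scalar estimate.}
Let $\cL_k\zeta=\mathsf F$ for $t>\tau$, with $|\zeta|\le B$. Let $\psi(t',y)$ be the kernel of $\partial_xP_\rho e^{(t-t')\partial_x^2}$, evaluated at $X(t')-y$. Differentiating $\int\psi\zeta\,dy$ in $t'$ gives
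\begin{equation}\label{rep}
\partial_xP_\rho\zeta(t,x)=\int\psi\zeta\,dy\Big|_{t'=\tau}+\int_\tau^t\!\!\int\Big(\psi\mathsf F+\zeta\,\partial_y\big[(\Lambda_k-\dot X)\psi\big]\Big)dy\,dt'.
\end{equation}
The first term is at most $C\|\zeta(\tau)\|_\infty(t-\tau)^{-1/2}$.

For $1<\rho<\rho_N$, the kernel has mean zero, and
\[
|\psi|+\rho|\psi_y|\le C\rho^{-2}e^{-c_1(t-t')/\rho^2}\langle(y-X)/\rho\rangle^{-8}
\]
for a suitable $c_1$. Also $\Lambda_k-\dot X=\int_X^y\Lambda_{k,x}$. So, for any splitting $\mathsf F=\mathsf F^\sharp+\mathsf F^\flat$, the double integral is at most
\begin{equation}\label{mid}
\frac C\rho\,I_{k,\rho}\big(B\hat v+|\mathsf F^\sharp|+\rho|\mathsf F^\flat_x|\big).
\end{equation}
For $\rho=1$ we have instead
\[
\int\langle y-X\rangle\big(|\psi|+|y-X||\psi_y|\big)dy\le C(t-t')^{-1/2}e^{-c(t-t')}.
\]
Note that $\hat v\le\Theta_1$. By Lemma \ref{W1}(1) and \eqref{mu}, if $|\mathsf F|\le B'\mu+B''\Theta_1$, then the double integral for $\rho=1$ is
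\begin{equation}\label{high}
\prec B'\sqrt\mu+(B+B'')\Theta_1 .
\end{equation}
Finally, $|\partial_xP_\rho\zeta|\le CB/\rho$ for $\rho>1$. This settles the block $\rho=\rho_N$ in both propositions. For the other blocks, it allows us to truncate each term of \eqref{mid} at the level $CB/\rho$.

\medskip\noindent\underline{Step 2. Proof of Proposition \ref{lin}.}
Take $\zeta=\ell_k\cS(t,\tau)g$. Then $B\le C\|g\|_\infty$ and $|\mathsf F|\le CB\hat v$. For $\rho=1$, use \eqref{high}. For the other blocks, use \eqref{mid}, Lemma \ref{W1}(3) and Lemma \ref{W2}. The function $p^0_{k,\rho}$ is the $p'$ that Lemma \ref{W2} associates with $C^{-1}\hat v_k$. It does not depend on $g$ or $\tau$.

\medskip\noindent\underline{Step 3. The first two bounds in Proposition \ref{nonlin}.}
Let $Z\in\cK(\lambda)$ and $w_{k,r}=\partial_xP_r\xi_k$. For $r>1$, frequency localization gives
\begin{equation}\label{bern}
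|w_{k,r}|+r|\partial_xw_{k,r}|\le C\varphi_r*|w_{k,r}|\le C\lambda\min\Big(\frac1r,\ \sqrt\mu+\Theta_r+r\,\varphi_r*p_{k,r}\Big).
\end{equation}
Since $p_{k,r}\le\min(\Theta_r,r^{-2})$, it follows that
\begin{equation}\label{sq}
\xi_{k,x}^2\prec\lambda^2\Big(\mu+\Theta_1^2+\sum_r\varphi_r*p_{k,r}\Big)\prec\lambda^2(\mu+\Theta_1).
\end{equation}
By Lemma \ref{W3} and \eqref{mu}, $\|\xi_{k,x}^2\|_i\prec\lambda^2$ for $i\ne k$. For $i=k$ this is part of \eqref{K}.

Let $\mathcal R$ be the inverse of the matrix with rows $\ell_k$. Then $Z_x=\mathcal R\xi_x+O(\lambda\hat v)$. By \eqref{kato}, $\|Q(u,Z_x)\|_i\prec\lambda^2$ for every $i$. Now \eqref{sup} gives the first two inequalities in \eqref{K} for $\mathcal TZ$, with $\lambda'\prec\lambda^2$.

\medskip\noindent\underline{Step 4. The third bound.}
Apply Step 1 to $\zeta=\ell_k\mathcal TZ$, with $\tau=t_0$, $\zeta(t_0)=0$ and $B\prec\lambda^2$. By \eqref{xieq} and \eqref{sq}, its source satisfies
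\[
|\mathsf F-\mathcal Q(t,x,\xi_x)|\prec\lambda^2(\hat v+\mu),\qquad\mathcal Q(t,x,w):=-\ell_kQ(u,\mathcal Rw).
\]
In particular $|\mathsf F|\prec\lambda^2(\mu+\Theta_1)$, and \eqref{high} settles the block $\rho=1$.

Let $1<\rho<\rho_N$. Write $w_r=(w_{k,r})_k$, and split $\xi_x=w^\sharp+w^\flat$ with $w^\sharp=\sum_{r\le\rho}w_r$. Take $\mathsf F^\flat=\mathcal Q(t,x,w^\flat)$, and put
\[
\bar p_r=r^{-2}V_{r^2}+\sum_j\varphi_r*p_{j,r}\le Cr^{-2}.
\]
Then $|w^\flat|\le C\lambda/\rho$ and $|w^\sharp|\prec\lambda(\sqrt\mu+\Theta_\rho+\sum_{r\le\rho}r\bar p_r)$. In each product $|w_{r'}||\partial_xw_r|$, apply the first alternative of \eqref{bern} to the factor of larger scale. This yields
\[
|w^\flat||w^\flat_x|\le C\lambda\sum_{r>\rho}r^{-2}\varphi_r*|w_r| .
\]
Moreover,
\[
\begin{gathered}
|\mathcal Q(t,x,\xi_x)-\mathsf F^\flat|\le C|w^\sharp|(|w^\sharp|+|w^\flat|),\\
|\mathsf F^\flat_x|\le C|w^\flat||w^\flat_x|+C(|u_x|+\hat v)|w^\flat|^2 .
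\end{gathered}
\]
Combining these bounds with \eqref{bern}, we obtain
\[
|\mathsf F^\sharp|+\rho|\mathsf F^\flat_x|\prec\lambda^2\Big(\mu+\frac{\sqrt\mu+\Theta_\rho}\rho\Big)+\lambda^2\Big(|u_x|+\hat v+\sum_{r\le\rho_N}\min\big(1,\tfrac\rho r\big)\bar p_r\Big).
\]
Insert this into \eqref{mid}. By \eqref{mu} and Lemma \ref{W1}(1), the first group contributes $\prec\lambda^2(\sqrt\mu+\Theta_\rho)$. In the second group, $|u_x|$ may be replaced by $\hat v$, because $\varphi_\rho*|u_x|\le C\varphi_\rho*\hat v$. By Lemma \ref{W1}, this group is then $\prec\lambda^2\sum_jp_j$, with $p_j$ of type $(j,\rho)$. Lemma \ref{W2} bounds the terms with $j\ne k$ by $\lambda^2\Theta_\rho$, and the truncated term with $j=k$ by $\lambda^2\rho\,p'_{k,\rho}$, where $(p'_{k,\rho})$ is admissible. Hence
\[
|\partial_xP_\rho\zeta|\prec\lambda^2\big(\sqrt\mu+\Theta_\rho+\rho\,p'_{k,\rho}\big),
\]
which completes the proof. \qed

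\end{document}
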